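\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\on}{\operatorname}
\newcommand{\MF}{\on{MF}}\newcommand{\Hom}{\on{Hom}}\newcommand{\End}{\on{End}}
\newcommand{\uHom}{\underline{\Hom}}\newcommand{\Mod}{\on{Mod}}
\newcommand{\Sh}{\mathit{Sh}}\newcommand{\SSi}{\on{SS}}\newcommand{\ssi}{\on{ss}}
\newcommand{\re}{\on{Re}}\newcommand{\im}{\on{Im}}\newcommand{\one}{\mathbf 1}

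\title{Mirror symmetry for Landau--Ginzburg $A$-models on $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each simplicial stacky fan in the positive orthant we attach a Lagrangian skeleton in $\C^n$. We show that its wrapped microlocal sheaves are the graded matrix factorizations of $X_1+\dots+X_n$ on the toric stack of the fan. The blow-up of the origin gives Nadler's theorem on $W=z_1\cdots z_n$. We deduce homological mirror symmetry for all convenient Newton nondegenerate singularities, and the Berglund--H\"ubsch conjecture for all invertible polynomials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper computes the Landau--Ginzburg $A$-model on $M=\C^n$ for a large class of superpotentials. For $W=z_1\cdots z_n$, Nadler \cite{N1} identified microlocal sheaves along a natural skeleton with $\on{Coh}(\mathbb P^{n-2})$. We show that this is one case of a theorem about arbitrary stacky fans, and that other cases give mirror symmetry for isolated singularities. The results bear on three subjects.

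\smallskip
{\em (1) Microlocal sheaves.} The coherent-constructible correspondence \cite{FLTZ,Ku} describes sheaves along the skeleton of a fan in $(\C^\times)^n$. Our first theorem is its counterpart in $\C^n$. The closest earlier work is \cite{N1}, its wrapped version \cite{N2}, and Gammage's paper \cite{G}. Gammage recast Nadler's theorem in terms of matrix factorizations on a blow-up, extended it to certain finite covers, and conjectured a general deformation principle behind it. In Floer theory, Abouzaid--Auroux \cite{AA} proved a mirror embedding theorem for toric Calabi--Yau models.

\smallskip
{\em (2) Berglund--H\"ubsch duality.} A conjecture of Takahashi and Ueda predicts that the Fukaya--Seidel category of an invertible polynomial is the category of maximally graded matrix factorizations of its transpose; see \cite{HS} for the history. It is known for sums of polynomials of types $A$ and $D$ \cite{FU} and in two variables \cite{HS}. For chain polynomials, Polishchuk--Varolgunes \cite{PV} proved a recursion on the $B$-side and sketched it on the $A$-side. A strategy of deforming from $(\C^\times)^n$ is outlined in \cite{G} and credited there to unpublished work of Gammage and Smith. We know of no earlier proof in general.

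\smallskip
{\em (3) Toric Landau--Ginzburg duality.} Clarke \cite{Cl} proposed a duality that exchanges the monomials of one toric model with the divisors of another. Harder--Lee \cite{HL} verified its prediction for irregular Hodge numbers in a large class of cases. Our second theorem is a homological statement of this kind, with $A$-side $\C^n$.

\subsection{Main results}

Fix a field $k$. Write $z_a=x_a+iy_a=|z_a|e^{2\pi i\theta_a}$, and let $\mu_a=\pi|z_a|^2$ be the components of the moment map.

A {\em stacky fan} will mean a finite simplicial fan $\Sigma$, with support $|\Sigma|\subset\R^n_{\ge0}$, and a nonzero integral {\em generator} $b$ on each ray. Each $\xi\in|\Sigma|$ has barycentric coordinates: $\xi=\sum s_b(\xi)\,b$, where $s_b\ge0$ and the $b$ with $s_b>0$ span a cone of $\Sigma$. Define
$$L_\Sigma=\{z\in M \mid \mu(z)\in|\Sigma|,\ \text{ and } z^b\in\R_{>0}\text{ whenever } s_b(\mu(z))>0\}.$$
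This is a closed, conic, semialgebraic isotropic subset. Let $\mu\Sh^w_{L_\Sigma}(M)$ be its category of wrapped microlocal sheaves.

Let $\cX_\Sigma$ be the smooth toric stack of $\Sigma$ over $k$. The coordinate characters $X_1,\dots,X_n$ are regular on it. Their sum $w$ has weight one for the diagonal $\mathbb G_m$, so it has a $\Z$-graded category $\MF(\cX_\Sigma,w)$ of equivariant matrix factorizations. All small categories are idempotent completed.

\begin{thm}\label{thm fan}
For every stacky fan $\Sigma$ there is an equivalence
$$\mu\Sh^w_{L_\Sigma}(M)\simeq\MF(\cX_\Sigma,X_1+\dots+X_n).$$
Both sides are also equivalent to the partially wrapped Fukaya category $\on{Perf}\cW(M,\partial_\infty L_\Sigma)$.
\end{thm}

\begin{example}\label{ex blowup}
Subdivide the orthant at $\delta=(1,\dots,1)$. Then $L_\Sigma$ is the skeleton of \cite{N1}, and $\cX_\Sigma$ is the total space of $\mathcal O_{\mathbb P^{n-1}}(-1)$. Since $w$ is linear on the fibers, $\MF(\cX_\Sigma,w)\simeq\on{Coh}(\mathbb P^{n-2})$ by \cite{Is}. This recovers Nadler's equivalence.

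More generally, let $\Sigma'$ be a simplicial stacky fan in $\Z^n/\Z\delta$ whose cones lie in cones of the fan of $\mathbb P^{n-1}$. Lift it to the boundary of the orthant and join it with $\delta$. The theorem then yields coherent sheaves on the preimage of $\mathbb P^{n-2}$ in $\cX_{\Sigma'}$. Nadler anticipated such a change of fan in \cite[\S1.1]{N1}.
\end{example}

Next let $f$ be a polynomial with $f(0)=0$ and an isolated singularity at the origin. Write $\cW(M,f)$ for the Fukaya category of $M$ stopped at a page of the Milnor open book (\S\ref{ss pages}). Stopping at a fiber in this way is the definition of the Fukaya--Seidel category adopted in \cite{GPS2} and \cite{G}.

Recall that $f$ is {\em convenient} if it contains a pure power of each variable. It is {\em nondegenerate} if, for each compact face of its Newton polyhedron, the sum of the terms on that face has no critical point in $(\C^\times)^n$. Triangulate the compact faces by lattice simplices, and let $\Sigma$ be the fan over the triangulation, with the vertices as generators. We call the triangulation {\em regular} if $\Sigma$ carries a strictly convex piecewise linear function. Regular triangulations always exist.

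\begin{thm}\label{thm newton}
Let $f$ be convenient and nondegenerate, and let $\Sigma$ come from a regular triangulation of its Newton boundary. Then
$\on{Perf}\cW(M,f)\simeq\MF(\cX_\Sigma,X_1+\dots+X_n)$.
\end{thm}

Finally, let $W=\sum_{j=1}^nz^{b_j}$ be an {\em invertible polynomial}, that is, a sum of Fermat, chain and loop polynomials in disjoint variables, with the usual condition that their exponents are at least $2$. Its transpose is $W^T=\sum_a\prod_jY_j^{b_{ja}}$. Let $\Gamma$ be the group of all diagonal matrices that rescale $W^T$.

\begin{thm}[Berglund--H\"ubsch conjecture]\label{thm BH}
For every invertible polynomial there is an equivalence of $\Z$-graded categories
$\on{Perf}\cW(M,W)\simeq\MF(\mathbb A^n,\Gamma,W^T)$.
\end{thm}

\begin{remark}
We do not revisit the comparison of $\cW(M,f)$ with Seidel's directed category of vanishing cycles, for which see \cite[\S8.6]{GPS1}. Nor do we treat the Lekili--Ueda conjecture on the Milnor fiber itself, which is the subject of \cite{G}.
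\end{remark}

\subsection{Sketch of arguments}

As in \cite{N1}, rotation of the coordinates makes sheaves on the space $\R^n$ of angles act on microlocal sheaves. We apply this action to the category $\cM_n$ of {\em all} conic microlocal sheaves on $\C^n$. This category is the $n$th tensor power of $\cM_1$. In turn, $\cM_1$ consists of modules over the endomorphism algebra of the real line, which we identify with that of a Koszul factorization.

A singular support estimate then singles out the objects supported on $L_\Sigma$, provided that the skeleton is invariant under coordinatewise rotation by square roots of unity, or by cube roots of unity. An arbitrary $L_\Sigma$ is the intersection of one skeleton of each kind, and the same holds for the mirror categories. This proves Theorem~\ref{thm fan}.

For the other two theorems, we deform the Milnor page until its core is exactly $\partial_\infty L_\Sigma$. The deformation adapts Abouzaid's tropical localization \cite{Ab} and Zhou's adapted potentials \cite{Zh}, as used for hypersurfaces in $(\C^\times)^n$ in \cite{GaS}.

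\subsection{Low-dimensional cases}

For $n=1$ and generator $r$, the skeleton consists of $r$ rays and $w=Y^r$. Both sides are perfect modules over the $A_{r-1}$-quiver. For $n=2$ and the single generator $(1,1)$, the skeleton is the thimble $\{z_2=\bar z_1\}$ of $z_1z_2$, and both sides are $\on{Perf}_k$.

\section{Matrix factorizations}

\subsection{Toric charts}

We use the same letter for a cone $\sigma$ and its set of generators. Let $R_\sigma=k[Y_b\mid b\in\sigma]$, with its {\em weight} grading by $\Z^\sigma$. Put
$$U_a=\prod_{b\in\sigma}Y_b^{b_a},\qquad S_\sigma=R_\sigma[v_1^{\pm1},\dots,v_n^{\pm1}],\qquad X_a=U_a/v_a,$$
where $v_a$ has the weight of $U_a$ and cohomological degree $-2$. The affine chart of $\cX_\Sigma$ is $\cX_\sigma=[\on{Spec}S_\sigma/\mathbb G_m^\sigma]$. The category $\MF(\cX_\sigma,w)$ is generated by finite free bigraded $S_\sigma$-modules with an operator $d$, of weight $0$ and degree $1$, such that $d^2=w$.

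Write $\cF(\Sigma)=\on{Ind}\MF(\cX_\Sigma,w)$. Zariski descent for matrix factorizations (see \cite{Pr,BFK}) gives
\begin{equation}\label{eq descent}
\cF(\Sigma)\simeq\lim_{\sigma\in\Sigma}\cF(\sigma).
\end{equation}

Let $r\sigma$ be the cone with generators $rb$. We denote its coordinates by $Y_b^{1/r}$, so that weights lie in $\frac1r\Z^\sigma$. Write $(f,g)$ for the rank one factorization with maps $f$ and $g$. For $r\ge2$, define
$$K_r=\bigotimes_{a=1}^n\big(U_a^{1/r},\,v_a^{-1}U_a^{1-1/r}\big).$$

\begin{lemma}\label{lem gen}
If $r\ge2$ divides $r'$, then the weight twists of $K_r$ generate $\cF(r'\sigma)$.
\end{lemma}

\begin{proof}
Let $N$ be a finite free factorization. Differentiating $d^2=w$ in $v_a$ shows that $U_a$ acts null-homotopically on $N$. So each $U_a^{1/r}$ is nilpotent on $N$ up to homotopy. Hence $N$ lies in the thick subcategory generated by twists of $N\otimes\mathrm{Kos}$, where $\mathrm{Kos}$ is the Koszul complex of the $U_a^{1/r}$.

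In each factor of $K_r$, the first map divides the second. So $K_r^\vee\otimes K_r$ is a sum of twists and shifts of $\mathrm{Kos}$. Finally, $N\otimes K_r^\vee$ is a finite free dg module over a graded regular ring, so it is a perfect module already in the homotopy category \cite[\S3]{Po}. Thus $N\otimes K_r^\vee\otimes K_r$ lies in the thick subcategory generated by twists of $K_r$.
\end{proof}

\begin{lemma}\label{lem inter}
For $r=1,2,3$, extension of scalars embeds $\cF(r\sigma)$ fully faithfully in $\cF(6\sigma)$. Moreover $\cF(\sigma)=\cF(2\sigma)\cap\cF(3\sigma)$.
\end{lemma}

\begin{proof}
The right adjoint takes the part with weights in $\frac1r\Z^\sigma$. It preserves finite free modules, and the unit is an isomorphism. The resulting projector $P_r$ onto $\cF(r\sigma)$ sends a free module with generator in weight $m$ to the submodule generated in weight $m$ rounded up to $\frac1r\Z^\sigma$. Rounding up to halves, then thirds, then halves is rounding up to integers. So $P_2P_3P_2=P_1$ as subfunctors of the identity.
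\end{proof}

\subsection{A Clifford algebra}

Take $n=1$ and $\sigma=\{1\}$, and put $\zeta=Y^{1/2}$. The dg $k[\zeta]$-algebra $C=\End(K_2)$ is $C^+[v^{-1}]$, where
$$C^+=k[\zeta]\langle\beta_1,\beta_2\rangle/(\beta_1^2,\beta_2^2),\qquad d\beta_i=\zeta,\qquad v=\beta_1\beta_2+\beta_2\beta_1.$$
The $\beta_i$ have weight $\frac12$ and degree $-1$. Put $u=\beta_1-\beta_2$, so that $u^2=-v$. As a module over $k[\zeta,u]$, the algebra $C^+$ is free on $1,\beta_1$. Hence $H^*(C^+)=k[u]$.

\begin{prop}\label{prop cliff}
Let $A$ be a weight graded dg $k[\zeta]$-algebra with $H^*(A)=k[u^{\pm1}]$, where $u$ has weight $\frac12$ and degree $-1$. Suppose that the part $B$ of $H^*(A\otimes^L_{k[\zeta]}k)$ of weight and degree zero has a nontrivial idempotent. Then $B\simeq k\times k$, and $A\simeq C$ as dg $k[\zeta]$-algebras.
\end{prop}

\begin{proof}
Take $A$ cofibrant, and represent $u$ by a cocycle. For degree reasons $\zeta=d\beta$ for some $\beta$. The cocycles $\beta u+u\beta$ and $\beta^2$ have classes $c_1u^2$ and $c_0u^2$ with $c_i\in k$. The algebra $B$ has basis $1$ and $\phi=\beta u^{-1}$, and $\phi^2-c_1\phi+c_0=0$. By hypothesis this quadratic has two distinct roots $\lambda_1,\lambda_2\in k$. The elements $\beta-\lambda_iu$ have differential $\zeta$, and their squares have class $(c_0-c_1\lambda_i+\lambda_i^2)u^2=0$.

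The algebra $k[\zeta]\langle\beta\rangle/(\beta^2)$, with $d\beta=\zeta$, has a cobar resolution. It is free on generators $\beta^{(j)}$, $j\ge1$, of weight $j/2$ and degree $1-2j$, with
$$d\beta^{(1)}=\zeta,\qquad d\beta^{(j)}=\sum_{0<i<j}\beta^{(i)}\beta^{(j-i)}\quad(j\ge2).$$
The obstruction to extending a map to $A$ over $\beta^{(j)}$ lies in weight $j/2$ and degree $2-2j$. This cohomology group vanishes for $j\ge3$. So both elements $\beta-\lambda_iu$ extend to maps from the resolution.

The free product of two such resolutions resolves $C^+$. We obtain a derived map $C^+\to A$, which on cohomology is the localization $k[u]\to k[u^{\pm1}]$. Thus $A$ and $C$ are both the derived localization of $C^+$ at $u$.
\end{proof}

\section{Geometry of $M=\C^n$}

\subsection{Preliminaries}\label{ss pages}

The Liouville form is $\sum\mu_ad\theta_a$, with Liouville field $\mathbf e=\sum\mu_a\partial_{\mu_a}$. We normalize $\{\mu_a,\theta_a\}=1$ and put $\mathsf X_g=\{g,\cdot\}$. Homogeneity refers to $\mathbf e$. We write $\hat z=z/|z|$, $|\mu|=\sum\mu_a$ and $\partial_b=\sum b_a\partial_{\mu_a}$. For a complex function $g$, put $D(g)=\{\re g,\im g\}$.

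Regard a smooth function $g$ on the sphere at infinity as homogeneous of degree $0$. Call it {\em admissible} if $G=H^\kappa g$ satisfies $D(G)>0$ on $M\setminus0$, for some $\kappa>0$ and some smooth positive $H(\mu)$ of degree one. Equivalently,
\begin{equation}\label{eq adm}
H\,D(g)+\kappa\,T(g)>0,\qquad\text{where } T(g)=\im(\bar g\{H,g\}).
\end{equation}
Then $G^{-1}(1)$ is symplectic, with Liouville field $Z=\mathbf e+\kappa\mathsf X_{\im G}/D(G)$. By homogeneity $ZH=H(1+O(H^{-\kappa}))$. So large sublevel sets of $H$ in $G^{-1}(1)$ are Liouville domains, and they project to Liouville hypersurfaces exhausting the {\em page} $\{g>0\}$.

Their core $\mathfrak c(g)$ is the largest compact subset of the page that is invariant under the characteristic foliation. It depends only on $g$. By \cite[\S1.1]{GPS1}, stopping at a Liouville hypersurface is equivalent to stopping at its core, and the category is invariant under deformations of the hypersurface. Hence {\em $\cW(M,\mathfrak c(g))$ is constant along any smooth path of functions satisfying \eqref{eq adm}}.

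Suppose $g=\sum_bg_b$, where $g_b$ is a constant times $c_b(\mu)\hat z^b$ with $c_b\ge0$. Work on the unit sphere. Let $\nabla$ be the holomorphic gradient of $g$, computed with the $c_b$ frozen and $\hat z$ replaced by $z$. Put $\nu=\sum g_bb$, so that $\nu_a=z_a\nabla_a$. On the torus, $D(g)=2\pi\sum(\partial_b\log|g_{b'}|)\re(g_b\bar g_{b'})$. Separating the contribution of $|\hat z^{b'}|$ and extending by continuity gives
\begin{align}
D(g)&=\min_{\lambda\in\C}|\nabla-\lambda\bar z|^2+2\pi\sum_{b,b'}(\partial_b\log c_{b'})\re(g_b\bar g_{b'}),\label{eq D}\\
T(g)&=2\pi\re(\bar g\,\partial_\nu H).\label{eq T}
\end{align}

\begin{lemma}\label{lem CR}
Let $f$ be a polynomial and $\psi(\mu)$ a smooth convex function of degree one. Put $g=f(e^{\partial_1\psi}\hat z_1,\dots,e^{\partial_n\psi}\hat z_n)$. Suppose $\re(\lambda\bar g)>0$ wherever $\nabla=\lambda\bar z$. Then \eqref{eq adm} holds for $H=|\mu|$ and all small $\kappa$, uniformly in compact families.
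\end{lemma}

\begin{proof}
The sum in \eqref{eq D} is $\on{Hess}\psi(\nu,\bar\nu)\ge0$. So $D(g)\ge0$, and $D(g)=0$ forces $\nabla=\lambda\bar z$. At such a point $\nu=\lambda\mu/\pi$ and $T(g)=2H\re(\lambda\bar g)>0$.
\end{proof}

If $f$ has an isolated singularity, the hypothesis holds for $g=f(\epsilon\hat z)$ and all small $\epsilon$ by \cite[\S\S2--4]{Mi}. This is the contact structure on the Milnor open book of \cite{CNP}. We define $\cW(M,f)=\cW(M,\mathfrak c(f(\epsilon\hat z)))$. If $f$ is weighted homogeneous, Euler's identity gives the hypothesis for every $\epsilon>0$, and we may take $\epsilon=1$.

\subsection{Lagrangian skeleta}\label{ss model}

We treat two cases together. Fix a small $\epsilon>0$.
\begin{itemize}
\item[(I)] $\Sigma$ is the cone on the exponents of an invertible polynomial, with its faces. Extend the $s_b$ linearly to the orthant and put $\tilde s_b=s_b$.
\item[(N)] $|\Sigma|$ is the whole orthant. Let $\tilde s_b(\mu)$ be a smooth average of $s_b(\mu+\mu')$ over positive vectors $\mu'$, so small that $|s_b(\mu+\mu')-s_b(\mu)|<\epsilon/4$ for all $b$.
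\end{itemize}
Put $\tilde H=\sum\tilde s_b$. On the open star of $b$, translation by $b$ changes only the coordinate $s_b$. So in both cases
\begin{equation}\label{eq star}
\partial_b\tilde s_{b'}=\delta_{bb'}\quad\text{and}\quad\partial_b\tilde H=1\qquad\text{wherever }s_b>\epsilon/2.
\end{equation}
The hypersurface $S=\{\tilde H=1\}$ is star-shaped, and we identify it with the sphere at infinity. Let $H$ be the function of degree one that equals $1$ on $S$.

Let $\chi$ be smooth and nondecreasing, zero exactly on $(-\infty,\epsilon]$, and equal to $1$ on $[2\epsilon,\infty)$. Let $\psi$ be smooth, convex and of degree one, and let $\ell_b$ differ from $\partial_b\psi$ by a constant. On $S$ consider the {\em model}
\begin{equation}\label{eq model}
g=\sum_b g_b,\qquad g_b=\chi(\tilde s_b)\,e^{\ell_b}\,\hat z^b.
\end{equation}

\begin{prop}\label{prop core}
If the model is admissible, then $\mathfrak c(g)=\partial_\infty L_\Sigma$.
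\end{prop}

\begin{proof}
Extend $g$ off $S$ by the formula \eqref{eq model}, and put $\vartheta=\arg g/2\pi$. By \eqref{eq star}, $\{\tilde H,\vartheta\}=1$. So the page $\{\tilde H=1,\vartheta=0\}$ is symplectic, and its characteristic foliation is directed by the Liouville field
$$Z=\mathbf e+c\,\mathsf X_\vartheta-(\mathbf e\vartheta)\mathsf X_{\tilde H},\qquad c=\mathbf e\tilde H>0.$$
Write $g_b/g=p_b+iq_b$, so that $\sum p_b=1$ and $\sum q_b=0$. Along $Z$ we have $\dot\mu=\mu-c\sum p_bb$, and therefore
$$\dot s_b=s_b-cp_b.$$
Since $p_b=0$ where $s_b\le3\epsilon/4$, the sign of each $s_b$ is constant along a trajectory. Let $J$ be the set of $b$ with $s_b>0$.

On $L_\Sigma\cap S$ all $g_b$ are nonnegative, and not all vanish. There $\partial_b\vartheta=0$ for $b\in J$, and $\mathbf e\vartheta=0$. So the arguments of $z^b$, $b\in J$, do not move. Thus $L_\Sigma\cap S$ is a compact invariant subset of the page.

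Conversely, take a forward trajectory that stays in a compact part of the page. We must show that it meets $L_\Sigma$. No $s_b$ is negative, since it would grow exponentially. Eventually $s_b\ge3\epsilon/4$ for all $b\in J$. From then on, \eqref{eq star} shows that $\tilde s_b-s_b$, for $b\in J$, and $c=\sum_Js_b$ are constant. Also $p_b\to0$ uniformly as $\tilde s_b\downarrow\epsilon$. So there is $\epsilon'>\epsilon$ such that eventually $\tilde s_b\ge\epsilon'$ for all $b\in J$.

In this compact region the $g_b$, $b\in J$, are bounded away from zero, and the others vanish. Consider the $J\times J$ matrix
$$\mathsf M_{bb'}=\partial_b\log|g_{b'}|=\delta_{bb'}\frac{\chi'}{\chi}(\tilde s_b)+\on{Hess}\Big(\psi+\tfrac12\sum_a\mu_a\log\frac{\mu_a}{|\mu|}\Big)(b,b').$$
It is symmetric and bounded. It is uniformly positive definite on vectors with coordinate sum zero, because the Hessian of the logarithmic term degenerates only in the direction $\mu$. By homogeneity $(\mathsf Ms)_b=s_b\chi'(\tilde s_b)/\chi(\tilde s_b)$, so $\mathsf Ms$ is the gradient of a function $\Psi(s)$.

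Put $e=s/c-p$, which has coordinate sum zero. Then $\dot s=ce$, and
$$\tfrac d{dt}\log|g_b|=c(\mathsf Me)_b,\qquad\tfrac d{dt}\arg g_b=c(\mathsf Mq)_b-\langle s,\mathsf Mq\rangle.$$
It follows that $\frac d{dt}\log g=c\langle p,\mathsf Me\rangle-c\langle q,\mathsf Mq\rangle$, and so
$$\tfrac d{dt}(\Psi/c-\log g)=c\langle e,\mathsf Me\rangle+c\langle q,\mathsf Mq\rangle.$$
The function being differentiated is bounded, and its derivative is uniformly continuous. Hence $e\to0$ and $q\to0$.

Now let $Q=\log(\sum|g_b|/g)\ge0$ and $\rho_b=|g_b|/\sum|g_{b'}|$. Then
$$\dot Q=c\langle\rho-p,\mathsf Me\rangle+c\langle q,\mathsf Mq\rangle.$$
The $p_b$, $b\in J$, are eventually bounded below by a positive number, so $\rho-p=O(|q|^2)$ and $Q\to0$. As $e\to0$, we have $\dot Q\ge0$ for large times. Hence $Q=0$ for large times. This says that $z^b>0$ for all $b\in J$.
\end{proof}

\subsection{Invertible polynomials}

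\begin{prop}\label{prop inv}
In case {\rm(I)}, $\cW(M,W)\simeq\cW(M,\partial_\infty L_\Sigma)$.
\end{prop}

\begin{proof}
We can write $b_j=m_je_j$ or $b_j=m_je_j+e_{j^+}$. Here $m_j\ge2$, $j^+\ne j$, and $j\mapsto j^+$ is injective where defined. Abbreviate $s_j=s_{b_j}$. Then $H=\sum s_j=\sum d_a\mu_a$, where $d_a>0$ are the weights of $W$. We have
$$\sum_j\mu_js_j=\sum_jm_js_j^2+\sum_js_js_{j^+}\ge\sum_js_j^2.$$
So if $\epsilon$ is small, every point of $S$ has an index $j$ with $z_j\ne0$ and $s_j>\epsilon$.

Put $\chi_t=1-t+t\chi$ and $g=\sum_j\chi_t(s_j/H)\hat z^{b_j}$, for $0\le t\le1$. This path joins $W(\hat z)$ to a model with $\psi=0$. By \eqref{eq T}, $T(g)=2\pi|g|^2$. So \eqref{eq adm} holds for large $\kappa$, provided that $D(g)>0$ wherever $g=0$.

At such a point, the terms of \eqref{eq D} that come from differentiating $H$ are multiples of $g$ and vanish. The rest of the sum is diagonal and nonnegative, as $\chi_t'\ge0$. It remains to exclude $\nabla=\lambda\bar z$. Euler's identity would give $0=g=\lambda\sum d_a|z_a|^2$, so we need only show $\nabla\ne0$.

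If some term of $g$ is nonzero, then $\nu\ne0$ because the $b_j$ are independent. Otherwise choose $j$ with $z_j\ne0$ and $s_j/H>\epsilon$. Its term vanishes, so $j^+$ is defined and $z_{j^+}=0$. The variable $z_{j^+}$ occurs in only one other monomial, with exponent at least $2$. So $\nabla_{j^+}=\chi_t(s_j/H)z_j^{m_j}\ne0$. Now apply Proposition~\ref{prop core}.
\end{proof}

\subsection{Nondegenerate singularities}

\begin{prop}\label{prop nondeg}
In the setting of Theorem~\ref{thm newton}, $\cW(M,f)\simeq\cW(M,\partial_\infty L_\Sigma)$.
\end{prop}

\begin{proof}
Let $h$ be strictly convex and piecewise linear on $\Sigma$. The function $N=\sum s_b$ is concave, since $\{N\ge1\}$ is the Newton polyhedron. For large $K$, put $f_K=\sum_be^{-Kh(b)}z^b$, summing over the generators. Below, $c$ and $c'$ denote positive constants independent of $K$.

{\em Step 1: dominant terms.} Let $g_b$ be the terms of $f_K$ at a nonzero point, and suppose $m=\max|g_b|\le1$. We claim that, for small $c$, the set $J=\{b:|g_b|\ge e^{-cK}m\}$ spans a cone of $\Sigma$.

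If a set $J$ spans no cone, write $\sum_Jb=\sum s_{b'}b'$ in barycentric coordinates. Then $\sum s_{b'}\ge|J|$ by concavity of $N$, and $\gamma_J=\sum_Jh(b)-\sum s_{b'}h(b')>0$. So
$$\prod_J|g_b|=e^{-K\gamma_J}\prod|g_{b'}|^{s_{b'}}\le e^{-K\gamma_J}m^{|J|}.$$
The claim follows once $c<\gamma_J/|J|$ for all such $J$.

Thus $\nu=\sum g_bb$ satisfies $|\nu|\ge c'm$ for large $K$. A compact facet containing $J$ gives a strictly positive covector $\alpha$ that equals $1$ on $J$, and $\sum g_b=\langle\alpha,\nu\rangle+O(e^{-cK}m)$. Consequently,
\begin{equation}\label{eq good}
\nu=\lambda\mu\text{ with }\mu\in\R^n_{\ge0}\quad\Longrightarrow\quad\re\Big(\lambda\sum\bar g_b\Big)>0.
\end{equation}
For the terms on a single compact face we have $\sum s_{b'}=|J|$, so the bound $|\nu|\ge c'm$ holds on the whole torus. Hence $f_K$ is nondegenerate.

{\em Step 2: from $f$ to $f_K$.} Among polynomials of bounded degree with a given Newton polyhedron, the nondegenerate ones form a Zariski open set. So a piecewise linear path $f_t$ of such polynomials joins $f$ to $f_K$. We claim that $f_t(\epsilon_0\hat z)$ satisfies the hypothesis of Lemma~\ref{lem CR} for all $t$ and all small $\epsilon_0$.

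If not, the curve selection lemma gives an analytic arc $(t(\tau),z(\tau))$ of points where it fails, with $z(0)=0$. Let $\alpha_a>0$ be the orders of vanishing of the coordinates that are not identically zero. Let $d$ be the minimum of $\langle\alpha,b\rangle$ over the monomials in these coordinates. By nondegeneracy, $\nu=(z_a\partial_af_t)_a$ has order exactly $d$ along the arc. By Euler's identity, $\langle\alpha,\nu\rangle=d\cdot f_t+o(\tau^d)$. Since $\nu$ is $\lambda$ times a nonnegative vector, this forces $\re(\lambda\bar f_t)>0$, a contradiction.

{\em Step 3: an adapted potential.} Put $|s|=(\sum s_b^2)^{1/2}$. For small $\epsilon_1>0$, the function $\psi_0=h-N+\epsilon_1|s|$ is convex. Indeed it is convex on each cone, and the creases of $h$ dominate those of $\epsilon_1|s|$. Inside a maximal cone, $\partial_b\psi_0-h(b)+1$ equals $\epsilon_1s_b/|s|$ if $b$ is a generator of that cone, and is negative otherwise.

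Let $\psi(\mu)$ be a smooth average of $\psi_0(A\mu)$ over matrices $A$ with positive entries, close to the identity. Then $\psi$ is smooth, convex and of degree one. Put $\ell_b=\partial_b\psi-h(b)+1$. Up to an error that is as small as we like,
$$\ell_b\le\epsilon_1s_b/|s|,\qquad\max_b\ell_b\ge\epsilon_1/\sqrt n.$$
So $\ell_b\le1$. For small $\epsilon$ in \S\ref{ss model} we also have, on $S$,
\begin{equation}\label{eq gap}
\tilde s_b\le2\epsilon\quad\Longrightarrow\quad\ell_b\le\max_{b'}\ell_{b'}-c.
\end{equation}
These choices are made before $K$, and $\epsilon_0$ is chosen after $K$.

Apply Lemma~\ref{lem CR} to $f_K$ and the potentials $(1-t)|\mu|\log\epsilon_0+tK\psi$. All terms have modulus at most $1$, so \eqref{eq good} verifies the hypothesis. This joins $f_K(\epsilon_0\hat z)$ to $e^{-K}\sum e^{K\ell_b}\hat z^b$.

{\em Step 4: cutting off.} On $S$ put $g=\sum(1-t+t\chi(\tilde s_b))e^{K\ell_b}\hat z^b$. We check \eqref{eq adm} with $\kappa=1$. At a given point, let $m=\max e^{K\ell_b}$, and let $g^\circ$ be the sum of the terms with $\tilde s_b>2\epsilon$. These terms have no cutoff nearby. Their exponents are independent, and their factors $|\hat z^b|$ are bounded below. By \eqref{eq gap}, the vector $\nu$ of $g^\circ$ therefore satisfies $|\nu|\ge c'm$.

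Convexity of $\psi$ and \eqref{eq D} give $D(g^\circ)\ge\on{dist}(\nu,\C\mu)^2$. By \eqref{eq star}, $\partial_\nu H=g^\circ/\mathbf e\tilde H$, so $T(g^\circ)$ is comparable to $|\partial_\nu H|^2$. As $\partial_\mu H=H>0$, the left side of \eqref{eq adm} for $g^\circ$ is at least a fixed multiple of $m^2$.

The $1$-jet of $g^\circ$ is $O(Km)$, and by \eqref{eq gap} that of $g-g^\circ$ is $O(Ke^{-cK}m)$. The left side of \eqref{eq adm} is quadratic in the $1$-jet, so it changes by $O(K^2e^{-cK}m^2)$. Hence $g$ is admissible for all $t$ when $K$ is large. At $t=1$ it is a model with potential $K\psi$, and Proposition~\ref{prop core} applies.
\end{proof}

\section{Landau--Ginzburg $A$-model}

\subsection{Microlocal sheaves}

Let $\Sh(U)$ be the dg category of all complexes of sheaves of $k$-vector spaces on a manifold $U$. Write $\SSi$ for singular support, and $\star$ for convolution with proper supports. We use the following facts, with the conventions of \cite{NS} for unbounded complexes. Here $V$ is a vector space and $F\in\Sh(U\times V)$.
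\begin{itemize}
\item[(S1)] The singular support of an external tensor product lies in the product of the singular supports. The same holds for external Hom, with the first factor negated. A closed bound on $\SSi$ is preserved by limits and colimits \cite[\S1]{GS}.
\item[(S2)] Every covector in $\SSi$ of the $!$- or $*$-pushforward of $F$ to $U$ is the limit of the $T^*U$-components of a sequence in $\SSi(F)$ whose $V^*$-components tend to $0$. The same holds for the $!$-restriction to $U\times0$, with $V$-components in place of $V^*$-components \cite[Theorems 1.12, 1.16]{GS}.
\item[(S3)] For a closed proper convex cone $\gamma\subset V$, we have $k_\gamma\star F=0$ if and only if no $V^*$-component of $\SSi(F)$ lies in the interior of the dual cone \cite[\S3]{GS}.
\end{itemize}

Tamarkin's category $\cT(U)$ consists of the $F\in\Sh(U\times\R_t)$ with $k_{[0,\infty)}\star F\simeq F$. Let $\tau$ be dual to $t$. Such $F$ have $\tau\ge0$ on $\SSi(F)$, and they are left orthogonal to all sheaves with $\tau\le0$. Write $\ssi(F)=\SSi(F)\cap\{\tau=1\}$. We need two more facts.
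\begin{itemize}
\item[(S4)] Let $F\in\cT(\R\times U)$, and let $\xi$ be the covector along $\R$. If $\xi\ge0$ on $\ssi(F)$, then $F\simeq k_{(-\infty,0)}[1]\star F$. If $\xi=0$ on $\ssi(F)$, then $F$ is pulled back from $\cT(U)$. Both follow from (S3) for quadrants.
\item[(S5)] The kernel $k_{\{t\ge c\cdot x\}}$ gives an equivalence $\cT(U\times\R^n_c)\simeq\cT(U\times\R^n_x)$, which acts on $\ssi$ by the Legendre transformation \cite[\S3]{T}.
\end{itemize}

Following \cite{N1}, write a point of $\{\tau=1\}\subset T^*(\R^n\times\R)$ as $(x,t;-y,1)$ and put $z=x+iy$. Let $\cM_n\subset\cT(\R^n)$ consist of the objects with $t=\frac12x\cdot y$ on $\ssi(F)$. By (S4), these are the objects that are conic for $(x,t)\mapsto(rx,r^2t)$. For them we view $\ssi(F)$ as a closed conic subset of $M$.

Define $\mu\Sh_L(M)\subset\cM_n$ by the condition $\ssi(F)\subset L$, and let $\mu\Sh_L^w(M)$ be its compact objects. Lemma~\ref{lem compare} compares this with the usual definition.

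\begin{lemma}\label{lem kunneth}
The kernel $k_{\{t\ge\sum c_ax_a|x_a|/2\}}$ gives an equivalence $\Theta:\Sh(\R^n_c)\to\cM_n$. Hence the external product, with convolution in $t$, is an equivalence $\cM_1^{\otimes n}\simeq\cM_n$.
\end{lemma}

\begin{proof}
The homeomorphism $x_a\mapsto x_a|x_a|/2$ identifies $\cM_n$ with the objects that are conic for the linear scaling of $(x,t)$. By (S5), these correspond to the objects of $\cT(\R^n_c)$ that are conic in $t$ alone. The latter are the sheaves $G\boxtimes k_{[0,\infty)}$. Finally, the kernel is an external product and $\Sh(\R^n)=\Sh(\R)^{\otimes n}$.
\end{proof}

\subsection{Symmetry}

Let $\theta\in\R^n$ act on $M$ by $(\theta\cdot z)_a=e^{2\pi i\theta_a}z_a$, and let $\xi$ be dual to $\theta$. We quantize this action in the manner of \cite{GKS}; compare \cite[\S4.1]{N1}. Let $\cQ_n\subset\cT(\R^n_\theta\times\R^n_x)$ consist of the objects on whose $\ssi$ we have $t=\frac12x\cdot y$ and $\xi=\mu(z)$.

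\begin{lemma}
Restriction to $\theta=0$ is an equivalence $\cQ_n\to\cM_n$. The extension $\tilde F$ of $F$ has
$$\ssi(\tilde F)=\{(\theta,\mu(z),z)\mid\theta\cdot z\in\ssi(F)\}.$$
\end{lemma}

\begin{proof}
On a small box $I$ of angles, the map $z\mapsto\theta\cdot z$ is a product of fixed quarter turns and shears $y\mapsto y+A(\theta)x$, with $A$ diagonal. Realize quarter turns by (S5), and shears by the diffeomorphisms $t\mapsto t+\frac12x\cdot Ax$. We obtain an autoequivalence of $\cT(I\times\R^n)$, local on $I$.

On $\ssi$ it sends $z$ to $\theta\cdot z$ and preserves $t-\frac12x\cdot y$. It subtracts from $\xi$ the quadratic Hamiltonian of the family, which is $\mu$. So it turns the condition $\xi=\mu(z)$ into $\xi=0$. By (S4), the local versions of $\cQ_n$ form a locally constant sheaf of categories on $\R^n_\theta$ with fiber $\cM_n$. Both assertions follow, as $\R^n$ is contractible.
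\end{proof}

By (S1) and (S2), convolution in $\theta$ preserves $\cQ_n$. So $(\Sh(\R^n),\star)$ acts on $\cM_n$, compatibly with external products. Explicitly, $G\star F$ is the $!$-pushforward along $\theta$ of $G\otimes F^+$, where $F^+$ is the pullback of $\tilde F$ by $\theta\mapsto-\theta$. We write $\theta\cdot F$ for the action of the skyscraper at $\theta$. Define $\uHom(F',F)\in\Sh(\R^n)$ by
$$\Hom(G,\uHom(F',F))=\Hom(G\star F',F).$$

\begin{lemma}\label{lem est}
Suppose $\SSi(G)$ lies in a closed conic $\Z^n$-periodic set $\Lambda$. Then
\begin{align*}
\ssi(G\star F)&\subset\{\theta\cdot z\mid z\in\ssi(F),\ (\theta,\mu(z))\in\Lambda\},\\
\SSi(\uHom(F',F))&\subset\{(\theta,\mu(z))\mid z\in\ssi(F'),\ \theta\cdot z\in\ssi(F)\}.
\end{align*}
\end{lemma}

\begin{proof}
Apply (S1) and (S2) to $G\star\tilde F$. A point of $\ssi(G\star F)$ is a limit of points $\theta_j\cdot z_j$, with $z_j\in\ssi(F)$, $(\theta_j,\xi_j)\in\Lambda$ and $\xi_j-\mu(z_j)\to0$. A subsequence of the $\theta_j$ converges modulo $\Z^n$. This gives the first bound.

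For the second, form the external Hom from $F'^+$ to $F$. Push it forward by $*$ along the difference map in $(x,t)$, and take the $!$-restriction to $x=0$. Call the result $\mathcal H\in\Sh(\R^n_\theta\times\R_t)$. By base change, its $!$-restriction to $t=0$ is $\uHom(F',F)$.

The sheaf $\mathcal H$ is conic in $t$. It is right orthogonal to sheaves with $\tau\le0$, since convolution with $F'^+$ kills them. Hence $\mathcal H\simeq\uHom(F',F)\boxtimes k_{(-\infty,0)}[1]$. So $(\theta,\xi)$ lies in $\SSi(\uHom(F',F))$ exactly when $(\theta,\xi)$ occurs in $\SSi(\mathcal H)$ at $t=0$, $\tau=1$.

For such a point, (S1) and (S2) give $\theta_j\to\theta$, $z_j'\in\ssi(F')$ and $z_j\in\ssi(F)$, with $\mu(z'_j)\to\xi$ and $z_j-\theta_j\cdot z_j'\to0$. Since $\mu$ is proper, a subsequence converges.
\end{proof}

\subsection{Sheaves on the space of angles}\label{ss ccc}

For a closed polyhedral cone $\gamma$ of covectors, let $\one_\gamma$ be the dualizing complex of the relative interior of $-\gamma^\vee$, extended by zero. These are idempotent algebras in $\Sh(\R^n)$, with $\one_\gamma\star\one_{\gamma'}\simeq\one_{\gamma\cap\gamma'}$. By (S3), applied to one half-space at a time, $G\simeq\one_\gamma\star G$ if and only if $\SSi(G)\subset\R^n\times\gamma$.

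Let $\cS_n=\cS_1^{\otimes n}$ be the category of such $G$ when $\gamma$ is the orthant. By (S4), the action on $\cM_n$ factors through $\cS_n$.

For a stacky cone $\sigma$, put
$$\Lambda_\sigma=\{(\theta,\xi)\mid\xi\in\sigma,\ \langle b,\theta\rangle\in\Z\text{ whenever }s_b(\xi)>0\}.$$
Let $\cA(\sigma)\subset\cS_n$ be the sheaves with singular support in $\Lambda_\sigma$. Note that $z\in L_\sigma$ if and only if $(\theta,\mu(z))\in\Lambda_\sigma$ for one, or equivalently every, choice of angles $\theta$ for $z$.

The affine case of the coherent-constructible correspondence \cite{FLTZ,Ku} describes $\cA(r\sigma)$. It is compactly generated by the objects
$$\one_\sigma(m)=k_{\{\langle b,\theta\rangle<m_b\text{ for all }b\in\sigma\}}[n],\qquad m\in\tfrac1r\Z^\sigma.$$
The complex $\Hom(\one_\sigma(m),\one_\sigma(m'))$ is $k$ if $m\le m'$ and is zero otherwise. Convolution adds the indices. So $\cA(r\sigma)$ is the symmetric monoidal category of graded dg $R_{r\sigma}$-modules.

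Under this identification, convolution with $\one_{\sigma'}$ for a face $\sigma'$ is extension of scalars along $Y_b\mapsto1$, $b\notin\sigma'$. Convolution with $\one_\sigma$, starting from the standard orthant, is extension of scalars along $Y_a\mapsto U_a$. All generators are ordinary sheaves placed in one fixed degree, so these compatibilities involve no higher coherence.

\subsection{The complex line}

Let $n=1$. We regard the algebra $C$ as an algebra in $\cS_1$ by \S\ref{ss ccc}. We regard factorizations over $k[Y^{1/6},v^{\pm1}]$ as right $C$-modules in $\cS_1$ via $\Hom(K_2,-)$. This is fully faithful by Lemma~\ref{lem gen}.

\begin{prop}\label{prop line}
There is an $\cS_1$-linear equivalence $\cM_1\simeq\Mod_C(\cS_1)$ under which $K_r$, for $r=2,3$, corresponds to an object $E_r$ with $\ssi(E_r)\subset\{z\mid z^r\in\R_{\ge0}\}$.
\end{prop}

\begin{proof}
Let $E=k_{\{t\ge0\}}$, so that $\ssi(E)=\R$. For $|\theta|<\frac14$, a direct check shows that $E^+$ is the constant sheaf on $\{t\ge\tan(2\pi\theta)x^2/2\}$. Hence, for $0<\theta<\frac14$ and $c=\tan2\pi\theta$,
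\begin{equation}\label{eq lines}
\theta\cdot E=\Theta(k_{(-c,c)})[1],\qquad(-\theta)\cdot E=\Theta(k_{[-c,c]}).
\end{equation}
The second formula also holds for $\theta=0$.

{\em Step 1: monadicity.} For $0\le c<c'$, the kernel of $k_{(-c',c')}\to k_{[-c,c]}$ is $k_{(-c',-c)}\oplus k_{(c,c')}$. So the objects \eqref{eq lines} generate $\cM_1$, and $\mathcal R=\uHom(E,-):\cM_1\to\cS_1$ is conservative.

The stalk of $G\in\cS_1$ at $\theta$ is $\on{colim}_{\theta'\downarrow\theta}\Gamma((-\infty,\theta'),G)$. So the stalk of $\mathcal R(F)$ is $\on{colim}\Hom(\theta'\cdot E,F)[1]$. For $0<\theta<\frac14$, the transition maps factor through sections of $\Theta^{-1}F$ over compact intervals, by \eqref{eq lines}. Thus this stalk commutes with colimits in $F$. By translation, so do all stalks.

So $\mathcal R$ preserves colimits. It is $\cS_1$-linear, because $\cS_1$ is generated by the invertible objects $k_{(-\infty,\theta)}[1]$. The Barr--Beck--Lurie theorem \cite{Lu} gives an $\cS_1$-linear equivalence $\cM_1\simeq\Mod_A(\cS_1)$, where $A=\uHom(E,E)$.

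{\em Step 2: the cohomology of $A$.} By Lemma~\ref{lem est}, $A$ lies in $\cA(2\sigma)$ for $\sigma=\{1\}$. So it is a graded dg $k[\zeta]$-algebra, whose part of weight $m\in\frac12\Z$ is $\Hom(E,m\cdot E)$.

By (S4), any object with $\ssi\subset\R$ is a sum of shifts of $E$. So $\frac12\cdot E\simeq E[j]$ for some $j$. Formula \eqref{eq lines} at $\theta=\frac18$ gives $\Hom(E,\frac14\cdot E)=k$ and $\Hom(E,-\frac14\cdot E)=k[-1]$. Hence $j=1$, in agreement with \cite[\S4.1]{N1}. Thus $H^*(A)=k[u^{\pm1}]$, with $u$ of weight $\frac12$ and degree $-1$.

{\em Step 3: an idempotent.} Let $N=k_{[-1/6,1/6)}[1]\in\cA(6\sigma)$. It is a twist of the cone of $Y^{1/3}$. The formula for $E^+$ gives
$$P:=N\star E=k_{\{-cx^2/2\le t<cx^2/2\}}[1],\qquad c=\sqrt3.$$
This sheaf splits as $P_+\oplus P_-$ according to the sign of $x$.

On the other hand, $\uHom(P,P)=\End(N)\otimes_{k[\zeta]}A$ as algebras. The cohomology of $\End(N)$ lies in weights $0,\frac16,-\frac16,-\frac13$. So the subalgebra with weights in $\frac12\Z$ has cohomology $k$, and it is equivalent to the $k[\zeta]$-algebra $k$. Hence $H^0\End(P)$ is the ring $B$ of Proposition~\ref{prop cliff}. That proposition gives $A\simeq C$ and $H^0\End(P)=k\times k$. We have the desired equivalence, with $E_2=E$.

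{\em Step 4: the object $E_3$.} The object $P$ corresponds to a twist of $(Y^{1/3},0)\otimes K_2$. Elementary changes of basis give
$$(Y^{1/3},0)\otimes(Y^{1/2},v^{-1}Y^{1/2})\simeq K_3\otimes(0,v^{-1}Y^{1/2})\simeq K_3\otimes(0,0).$$
This is a sum of two shifted twists of $K_3$, and the two twists differ by $\frac12$. So one of them is a twist by an element of $\frac13\Z$. Since $H^0\End(P)=k\times k$, that summand corresponds to $P_+$ or to $P_-$.

The linear autoequivalence $F\mapsto\frac12\cdot F[-1]$ fixes $E$ and exchanges $P_+$ with $P_-$. Composing with it if necessary, we may assume that the summand is $P_-$. Now $\ssi(P_-)$ lies in the rays at angles $\theta=\frac13$ and $\frac23$. Rotation by $\frac13\Z$ preserves $\{z^3\ge0\}$, so $E_3$ has the stated property.
\end{proof}

\section{Mirror symmetry}

Lemma~\ref{lem kunneth} and Proposition~\ref{prop line} give an $\cS_n$-linear equivalence
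\begin{equation}\label{eq univ}
\cM_n\simeq\Mod_{C^{\boxtimes n}}(\cS_n).
\end{equation}
From now on $E_r$ denotes the $n$th external power of the object in Proposition~\ref{prop line}. The forgetful functor in \eqref{eq univ} is $\uHom(E_2,-)$. By (S1) and (S2), every point of $\ssi(E_r)$ has angles in $\frac1r\Z^n$.

\subsection{A single cone}

\begin{prop}\label{prop affine}
There are equivalences $\mu\Sh_{L_\sigma}(M)\simeq\cF(\sigma)$, natural in $\sigma$. For a face $\sigma'$, they carry convolution with $\one_{\sigma'}$ to restriction to $\cX_{\sigma'}$.
\end{prop}

\begin{proof}
Abbreviate $\cM^r=\mu\Sh_{L_{r\sigma}}(M)$ and $\cA^r=\cA(r\sigma)$. Let $r\in\{2,3\}$ and $r'\in\{r,6\}$. The set $\Lambda_{r'\sigma}$ is invariant under translation by $\frac1r\Z^n$. So Lemma~\ref{lem est} gives
\begin{equation}\label{eq incl}
\cA^{r'}\star E_r\subset\cM^{r'},\qquad\uHom(E_r,\cM^{r'})\subset\cA^{r'}.
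\end{equation}

Take $r=2$ and $r'=6$. The category $\Mod_{C^{\boxtimes n}}(\cA^6)$ is generated by free modules, so \eqref{eq incl} shows that \eqref{eq univ} identifies it with $\cM^6$. By \S\ref{ss ccc}, it is the category of graded dg modules over the extension of $C^{\otimes n}$ to $R_{6\sigma}$. That algebra is $\End(K_2)$. So Lemma~\ref{lem gen} gives
$$\cM^6\simeq\cF(6\sigma).$$
This equivalence takes $G\star E_r$ to $G\otimes K_r$ for $G\in\cA^6$. By construction it is natural for passage to faces.

We claim that $\cA^r\star E_r$ generates $\cM^r$ for $r=2,3$. Suppose $F\in\cM^r$ is right orthogonal to it. Then $\uHom(E_r,F)$ lies in $\cA^r$ and is right orthogonal to $\cA^r$, so it vanishes. Hence $F$ is right orthogonal to $\cA^6\star E_r$. That collection generates $\cM^6$ by Lemma~\ref{lem gen}, so $F=0$.

By Lemma~\ref{lem gen} again, $\cM^r$ therefore corresponds to $\cF(r\sigma)$ for $r=2,3$. Finally, $L_\sigma=L_{2\sigma}\cap L_{3\sigma}$, so $\cM^1=\cM^2\cap\cM^3$. By Lemma~\ref{lem inter}, this corresponds to $\cF(\sigma)$.
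\end{proof}

\subsection{Gluing}

The next statement is the analogue in $\C^n$ of Kuwagaki's gluing theorem \cite{Ku}.

\begin{prop}\label{prop glue}
Convolution with the $\one_\sigma$ gives an equivalence
$$\mu\Sh_{L_\Sigma}(M)\simeq\lim_{\sigma\in\Sigma}\mu\Sh_{L_\sigma}(M).$$
\end{prop}

\begin{proof}
The functor is defined by Lemma~\ref{lem est}. Its right adjoint sends $(F_\sigma)$ to the finite limit $\lim_\sigma F_\sigma$. The counit is an equivalence, because
$$\one_{\sigma'}\star\lim_\sigma F_\sigma\simeq\lim_\sigma F_{\sigma\cap\sigma'}\simeq F_{\sigma'}.$$
It remains to show that the functor is conservative.

Suppose $\one_\sigma\star F=0$ for all $\sigma$, and put $G=\uHom(E_2,F)$. Then $\one_\sigma\star G=0$ for all $\sigma$, and $\SSi(G)\subset\R^n\times|\Sigma|$. Choose a finite arrangement of linear hyperplanes such that each of its closed cones $\gamma$ meets $|\Sigma|$ inside a single cone $\sigma$ of $\Sigma$. To get one, start from an arrangement that subdivides $\Sigma$, and refine its barycentric subdivision.

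By (S1) and (S2), $\one_\gamma\star G$ has singular support in $\R^n\times\sigma$. So $\one_\gamma\star G\simeq\one_\sigma\star\one_\gamma\star G=0$. Each hyperplane, with closed half-spaces $\gamma_\pm$, gives a triangle
$$k_{\{0\}}\to\one_{\gamma_+}\oplus\one_{\gamma_-}\to\one_{\gamma_+\cap\gamma_-}.$$
Convolving these triangles expresses the unit $k_{\{0\}}$ as a finite extension of shifts of the $\one_\gamma$. Hence $G=0$, and $F=0$ by \eqref{eq univ}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{lemma}\label{lem compare}
For $L=L_\Sigma$, the category $\mu\Sh_L(M)$ is equivalent to the global sections over $L$ of the sheaf of categories $\mu\mathit{sh}_L$ of \cite{N2,NS}.
\end{lemma}

\begin{proof}
Both categories are invariant under rotation. Every nonzero $z\in L$ has $z^b>0$ for some generator $b$. So after rotating by $\theta$, with all $\langle b,\theta\rangle\notin\frac14\Z$, we have $L\cap i\R^n=\{0\}$. Then $|y|\le c|x|$ on $L$ for some $c$.

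Let $\Lambda\subset\{\tau>0\}$ be the conic lift of $L$. It is closed away from the zero section, lies over $\{|t|\le c|x|^2\}$, and meets the fiber over the origin in one ray. Scaling contracts $\Lambda$ to that ray. In this position, the global sections of $\mu\mathit{sh}_L$ are the sheaves on $\R^n\times\R$ with singular support in $\Lambda$ and the zero section, modulo constant sheaves \cite[\S4.1]{N1}, \cite[\S3]{N2}.

So it suffices to show that each $F\in\mu\Sh_L(M)$ has no nonzero covector with $\tau=0$ in its singular support. For then convolution with $k_{[0,\infty)}$ identifies this quotient with $\mu\Sh_L(M)$.

On $\{t<-c|x|^2\}$ the sheaf $F$ is constant in $t$. It vanishes there, because $F\simeq k_{[0,\infty)}\star F$. Outside $\Lambda$ and the zero section, $\SSi(F)$ lies in $\{\tau=0\}$. By involutivity \cite[\S6.5]{KS}, this part of $\SSi(F)$ is invariant under translation in $t$. So it is empty.
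\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm fan}]
Propositions~\ref{prop affine} and~\ref{prop glue}, with \eqref{eq descent}, give $\mu\Sh_{L_\Sigma}(M)\simeq\cF(\Sigma)$. Taking compact objects proves the first assertion.

For the second we use \cite[Theorem 1.4]{GPS2}. It states that, for a stably polarized real analytic Weinstein manifold with a stop whose relative core $L$ is subanalytic and isotropic, the opposite of $\on{Perf}\cW$ is the category of compact objects of $\mu\mathit{sh}_L(L)$. It applies to $M$ and $L_\Sigma$, and $M$ has a unique stable polarization. By Lemma~\ref{lem compare},
$$\on{Perf}\cW(M,\partial_\infty L_\Sigma)\simeq\MF(\cX_\Sigma,w)^{\mathrm{op}}.$$
Duality identifies the right side with $\MF(\cX_\Sigma,-w)$. The automorphism $v_a\mapsto-v_a$ identifies this with $\MF(\cX_\Sigma,w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm newton}]
Combine Theorem~\ref{thm fan} with Proposition~\ref{prop nondeg}.
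\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm BH}]
Let $\sigma$ be the cone on $b_1,\dots,b_n$. Theorem~\ref{thm fan} and Proposition~\ref{prop inv} give $\on{Perf}\cW(M,W)\simeq\MF(\cX_\sigma,w)$.

The right side consists of factorizations over $S_\sigma$ graded by $\Z^n\oplus\Z\omega$, where $\omega$ is the degree of $w$. The unit $v_a$ has degree $\sum_jb_{ja}e_j-\omega$, and these $n$ degrees are independent. So we may set each $v_a=1$ and divide the grading group by their span. This leaves the ring $k[Y_1,\dots,Y_n]$ with potential $\sum_aU_a=W^T$, graded by
$$(\Z^n\oplus\Z\omega)\Big/\Big\langle\,\omega-\sum_jb_{ja}e_j\ \Big|\ a=1,\dots,n\Big\rangle.$$
This is the character group of $\Gamma$.
\end{proof}

\end{document}
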